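\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\ar}{\leftrightarrow}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\nm}[2]{\|#1\|_{[#2]}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Piv}{Piv}

\begin{document}

\title[The Alexander--Orbach conjecture for the discrete GFF]{The Alexander--Orbach conjecture for level set percolation of the discrete GFF in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

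\begin{abstract}
Critical level set clusters of the Gaussian free field have been studied in depth on the metric graph. There the critical level and the two point function are explicit, and a loop soup provides the BK inequality. The field on $\Z^d$ itself has none of these features.

We prove the Alexander--Orbach conjecture for the discrete field in all sufficiently high dimensions. On every incipient infinite cluster, that is, under every limit point of the critical measure conditioned on a large cluster, the random walk has spectral dimension $4/3$. We also determine the chemical one arm probability and the chemical volume growth up to constants. The main tool is a comparison principle which bounds disjoint arms by independent ones, at the cost of moving their starting points by an integrable kernel. It is established together with the bounds on the two point function that it requires, in a bootstrap driven by the sharp form of Young's inequality.
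\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Random walk on a critical percolation cluster is anomalously slow. Alexander and Orbach \cite{AO} predicted that its spectral dimension is $4/3$, a value now understood to belong to the mean field regime. Kesten \cite{Ke} found the corresponding exponents on the critical tree. The prediction was proved for spread-out oriented percolation by Barlow, J\'arai, Kumagai and Slade \cite{BJKS}, and for high dimensional bond percolation by Kozma and Nachmias \cite{KN}. See \cite{BH} for recent scaling limits. These works use independence and the van den Berg--Kesten (BK) inequality throughout, in particular in the lace expansion \cite{HS} which supplies their input.

A basic question is whether this picture survives strong correlations. The standard test case is the level set $\{\varphi\ge h\}$ of the massless Gaussian free field (GFF) on $\Z^d$, introduced by Lebowitz and Saleur \cite{LS}. Its correlations are not summable in any dimension. The phase transition is non-trivial \cite{RS} and sharp \cite{DGRS}, and Drewitz and Rodriguez \cite{DR} found the asymptotics of the critical level $h_*$ as $d\to\infty$. They pointed to the absence of a BK inequality as a severe obstruction. On regular trees, where the clusters are branching processes, the critical phase was analyzed by \v Cern\'y and Locher \cite{CL}.

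On $\Z^d$, work on critical geometry has therefore concentrated on the metric graph version of the model. Lupu \cite{Lu} showed that its critical level is zero, computed its two point function, and identified its clusters with those of a Poisson loop soup. Werner \cite{W1} described the expected picture for $d>6$ and later found a switching identity \cite{W2}. Cai and Ding \cite{CD} obtained the Euclidean one arm exponent; see also \cite{RSZ}. Ganguly and Nam \cite{GN} proved the Alexander--Orbach conjecture for $d>20$, and Ganguly and Jing \cite{GJ} obtained the chemical one arm exponent for all $d>6$. All of this uses the exact solvability of the metric graph model, which is lost for the discrete field.

\medskip
\noindent\textbf{Our contributions.} We prove the Alexander--Orbach conjecture and determine the intrinsic exponents for the original, discrete model when $d$ is large. Two techniques are developed.

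\smallskip
\noindent(1) The first compares disjoint arms of the GFF with arms in independent fields. It takes the place of the BK inequality and loses only a constant factor.

\smallskip
\noindent(2) The second controls the critical two point function using only differential inequalities that hold up to constant factors. No expansion is needed.

\subsection{Model and notations}
Let $D$ be the transition kernel of simple random walk on $\Z^d$ and $g=\sum_{n\ge0}D^n$ its Green function. The GFF $\varphi$ is the centered Gaussian field with $\E[\varphi_x\varphi_y]=g(x-y)$. Given a level $h$, a site $x$ is \emph{open} if $\varphi_x\ge h$. We write $\P_h$ when the level needs to be shown.

Paths are nearest neighbor and self-avoiding, and their length is their number of steps. An \emph{arm} from $z$ is an open path starting at $z$, possibly of length zero. Arms from $z$ are \emph{disjoint} if they share only $z$. Let $\cC(x)$ be the open cluster of $x$ and $\cC=\cC(0)$. Put
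\[
\tau_h(x)=\P_h(0\ar x),\qquad \tau_h^+=\delta_0+\tau_h,\qquad \chi(h)=\E_h|\cC|,
\]
and $h_*=\inf\{h:\P_h(|\cC|=\infty)=0\}$.

We write $B(x,r)$ for the ball of radius $r$ in the graph metric of $\cC(x)$, called the chemical distance, and $\partial B(x,r)$ for the sphere. On $\Z^d$, $|\cdot|$ is the $\ell^1$ norm, $\B_r=\{x:|x|\le r\}$ and $b(r)=|\B_r|$.

An \emph{incipient infinite cluster (IIC) measure} is any weak limit point $\P_\infty$, on $\{0,1\}^{\Z^d}$, of $\P_{h_*}(\,\cdot\mid|\cC|\ge n)$ as $n\to\infty$. Such measures exist by compactness, and $\cC$ is infinite under each of them.

\subsection{Main results}
There is $d_0$ such that the following theorems hold for all $d\ge d_0$, with constants depending on $d$.

\begin{theorem}[Alexander--Orbach conjecture]\label{AO}
Let $\P_\infty$ be an IIC measure. Let $(X_n)$ be simple random walk on $\cC$ started at $0$, with law $P^\cC$, and let $T_r$ be its hitting time of $\partial B(0,r)$. For $\P_\infty$-almost every $\cC$,
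\[
\lim_{n\to\infty}\frac{\log P^\cC(X_{2n}=0)}{\log n}=-\frac23,\qquad
\lim_{r\to\infty}\frac{\log E^\cC T_r}{\log r}=3,
\]
and $\log|\{X_0,\dots,X_n\}|/\log n\to2/3$ almost surely. In particular the spectral dimension is $4/3$.
\end{theorem}

The next result describes the intrinsic geometry behind these exponents.

\begin{theorem}\label{geom}
For all integers $r\ge1$,
\begin{equation}\label{chem}
\frac cr\le\P_{h_*}(\partial B(0,r)\ne\emptyset)\le\frac Cr,\qquad cr\le\E_{h_*}|B(0,r)|\le Cr .
\end{equation}
Moreover, for every IIC measure and every $\lambda\ge1$,
\begin{equation}\label{iic}
\P_\infty\Big(\frac{r^2}\lambda\le|B(0,r)|\le\lambda r^2,\ R_{\rm eff}(0,\partial B(0,r))\ge\frac r\lambda\Big)\ge1-\frac C{\sqrt\lambda}.
\end{equation}
\end{theorem}

Our last theorem is the simplest case of the comparison principle. Proposition \ref{BK} also allows constraints on the lengths of the arms.

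\begin{theorem}\label{BKintro}
For $h\in[h_*,h_*+1]$ and $k\le3$ there is $\mu\ge0$ on $(\Z^d)^k$, of total mass at most $C$, such that for all $x_1,\dots,x_k$,
\[
\P_h(\text{there are disjoint arms from $0$ to }x_1,\dots,x_k)\le\sum_{w_1,\dots,w_k}\mu(w_1,\dots,w_k)\prod_{i=1}^k\tau^+_h(x_i-w_i).
\]
\end{theorem}

\begin{remark}
The conclusions are expected for all $d>6$, but our $d_0$ is large and we have not computed it. We do not prove that the IIC measure is unique, and we do not treat Euclidean exponents.
\end{remark}

\subsection{Key ideas and ingredients in the proofs}
Suppose we knew that $-\partial_h\tau\lesssim\tau*\tau$ and $-\partial_h\chi\gtrsim\chi^2$. Young's inequality would show that $\|\tau\|_p$ grows at most like a power of $\chi$, the power being a ratio of the implicit constants. But the constant in Young's inequality on $\mathbb R^j$ is exponentially small in $j$ \cite{Be}. On the lattice we recover this gain from the reflection symmetries. The power then becomes tiny, and one more integration shows that $\|\tau\|_p$ is bounded, for a $p$ close to $1$. Consequently we can afford to lose any fixed power of $d$ in the two differential inequalities. As in \cite{HS} and in the expansion-free approach of \cite{DP} to independent percolation, the argument is run as a bootstrap.

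The main difficulty is to decouple two arms. They attract each other through the field, and a priori they could travel side by side forever. We exclude this by showing that a long open path rarely returns close to its starting point (Proposition \ref{loop}). A long circuit either has a stretch far from the rest of the circuit, or contains many well separated short circuits, and this dichotomy drives an induction on scales. We then explore a cluster up to the last scale at which a near return occurs. Beyond that scale, the joint density of the arms is within a factor $e$ of a product.

For the IIC we need only two first moment bounds: one on the volume of balls, and one on the density of sites with two long arms. The lower bounds on volume and resistance follow from these by mass transport.

Several tools are borrowed. Relative entropy along explorations is used as in \cite{DM,H2}, and the contraction in Section \ref{sec:arm} is modeled on \cite{EGPS}. Lemma \ref{thin} uses a Gaussian form of the argument of \cite{OSSS}, in the spirit of \cite{DRT,H1}. The finite range decomposition is that of \cite{DGRS}. Bounding chemical balls by changing the parameter goes back to \cite{Sa}, the tree graph bound to \cite{AN}, and the cutsets in Section \ref{sec:iic} are the lanes of \cite{NP,KN}.

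\subsection{Organization of the article}
Section \ref{sec:pre} collects preliminaries. Sections \ref{sec:vol}--\ref{sec:bk} prove the comparison principle under a bootstrap hypothesis, which is verified in Section \ref{sec:boot}. Section \ref{sec:arm} proves \eqref{chem}. Section \ref{sec:iic} proves \eqref{iic} and Theorem \ref{AO}. Three technical lemmas are proved in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:pre}

\subsection{Conventions and known inputs}
Until Section \ref{sec:thermo}, $c$ and $C$ are absolute constants, and $d$ is large in terms of all parameters fixed so far. We use three known facts.
\begin{itemize}
\item $h_*=(1+o(1))\sqrt{2\log d}$ as $d\to\infty$ \cite[Theorems 0.2 and 0.3]{DR}.
\item $\chi(h)<\infty$ for $h>h_*$ \cite[Corollary 1.2]{DGRS}.
\item Increasing functions of $\varphi$ are positively correlated (FKG), since $g\ge0$ \cite{Pi}.
\end{itemize}
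Put $h_1=3\sqrt{\log d}$. At levels $h\le h_1$ a site is open with probability at least $d^{-5}$.

For $\alpha\in[0,1)$ let $\nm f\alpha=\|f\|_{1/(1-\alpha)}$. This decreases in $\alpha$, and the inequalities of Young and H\"older read
\[
\nm{f*f'}{\alpha+\alpha'}\le\nm f\alpha\nm{f'}{\alpha'},\qquad\nm f\alpha^2\le\|f\|_1\nm f{2\alpha}.
\]
Let $\rad(s)=\min\{r:b(r)\ge s\}$. Since $b(r+r')\le b(r)b(r')$, we have $b(\rad(s))\le(2d+1)s$ for $s\ge 1$.

\subsection{Random walk and convolution estimates}
The next two lemmas are proved in Section \ref{sec:app}.

\begin{lemma}\label{heat}
There is an absolute $c_0\in(0,1/2]$ such that $\sum_{j\ge n}\|D^j\|_\infty\le b(n)^{-c_0}$ for all $n\ge1$. Thus $g(0)=1+o(1)$ and $g(x)\le b(|x|)^{-c_0}$ for $x\ne0$. Also $\nm g\alpha\le2$ for each fixed $\alpha>0$, and $\nm g{2/(c_0d)}\le2d$.
\end{lemma}

\begin{lemma}\label{young}
For $\alpha\in(0,1/2)$ there is $\mathsf A=\mathsf A(\alpha)<1$ with the following property. Let $\sigma\ge0$ be invariant under sign changes of coordinates and supported on points with at least $j$ non-zero coordinates. Then $\nm{\sigma*f*f'}{2\alpha}\le\mathsf A^j\|\sigma\|_1\nm f\alpha\nm{f'}\alpha$ for all $f,f'\ge0$.
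\end{lemma}

Short paths can be counted. Put $n_0=d^{c_0/2}$ and $c_1=c_0/4$. If $|A|\le4n_0$, then $\sum_{x\in A}\varphi_x$ has variance $(1+o(1))|A|$. Hence for $h\ge h_*$,
\begin{equation}\label{set}
\P_h(A\text{ is open})\le d^{-(1-o(1))|A|}.
\end{equation}
For $n\le4n_0$ we have $b(n)\ge d^{n/2}$. So at most $(2d)^nd^{-c_0n/2}$ sequences of $n$ unit steps have a prescribed sum. Therefore
\begin{equation}\label{count}
\varpi_n:=\sup_v\P_h(\text{there is an arm of length $n$ from $0$ to $v$})\le d^{-c_1n},\qquad1\le n\le2n_0 .
\end{equation}

\subsection{Explorations}
An \emph{exploration} reveals $\varphi$ at distinct sites $w_1,w_2,\dots$. The next site, or the decision to stop, is a function of the values already seen.

Given that a set $K$ has been revealed, $\varphi$ is Gaussian. Its covariance is the Green function $g_K$ of the walk killed on $K$. Its mean $m_K(x)$ is the expected value of $\varphi$ at the point where the walk from $x$ first hits $K$, counted as zero if it never does. Similarly, given all other values, $\varphi_z$ is normal with mean $D\varphi_z$ and variance $1$.

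For $w\notin K$ we have $1\le g_K(w,w)\le2$. Since $\|I-D\|\le2$, we also have $g_K\ge\frac12I$ on $K^c$. Hence, for finite $E\subset K^c$,
\begin{equation}\label{energy}
\langle\psi,(g_K|_E)^{-1}\psi\rangle\le2\sum_{w\in E}\psi(w)^2 .
\end{equation}

\begin{lemma}[Entropy bound]\label{ent}
Let $\varphi$ be Gaussian with covariance $g_K$ and any mean, where $K$ is finite or empty. Let $A$ be an event whose occurrence is certified in finitely many steps by an exploration of $K^c$, and let $E$ be the revealed set. For deterministic $\psi$,
\[
\P(\varphi+\psi\in A)\le2\P(\varphi\in A)+2\E\sum_{w\in E}\psi(w)^2 .
\]
\end{lemma}

\begin{proof}
By monotone convergence we may assume that the number of steps is bounded. The shift by $\psi$ changes the conditional mean at each step. The squares of these changes, divided by the conditional variances, add up to the left side of \eqref{energy}. So the relative entropy of the law of the exploration of $\varphi$, with respect to that of $\varphi+\psi$, is at most $\E\sum_E\psi^2$. Relative entropy dominates the squared Hellinger distance, and hence the squared difference of the square roots of the two probabilities.
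\end{proof}

\begin{lemma}[Restart]\label{restart}
Let $K$ be finite, $a\in\mathbb R^K$ and $H=\|a\|_\infty+2\sqrt{\log(4|K|)}$. Let $A_x$ be the event that an open path in $K^c$ joins $x$ to a neighbor of $K$. At any level,
\[
\sum_{x\notin K}\P(A_x\mid\varphi_K=a)\le CdH^2|K|^{3/2}(1+\chi).
\]
The same holds for paths restricted to a finite set $\Lambda$, with $\chi$ replaced by the largest expected size $\chi_\Lambda$ of a cluster in $\Lambda$.
\end{lemma}

\begin{proof}
With probability at least $1/2$, a sample $a'$ of $\varphi_K$ satisfies $\|a'\|_\infty\le2\sqrt{\log(4|K|)}$. The laws conditioned on $a$ and on such an $a'$ differ by a shift bounded by $H\,g*\one_K$. Explore the cluster of $x$ in $K^c$, revealing a set $E_x$. Apply Lemma \ref{ent} and integrate over $a'$:
\[
\tfrac12\P(A_x\mid\varphi_K=a)\le2\P(A_x)+2H^2\sum_w(g*\one_K)(w)^2\,\P(w\in E_x).
\]
Now $\sum_x\P(A_x)\le2d|K|\chi$ and $\sum_x\P(w\in E_x)\le1+2d\chi$. Finally, $\|g*\one_K\|_2\le\|g\|_{4/3}|K|^{3/4}$.
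\end{proof}

\begin{lemma}[Forgetting distant sites]\label{forget}
Let $K''\subset K'$ be finite and $y\notin K'$. Suppose that $|\varphi|\le H$ on $K'\cup\{y\}$, where $H\ge1$, and that $\e=\sum_{z\in K'\setminus K''}g(y-z)\le1$. Then the conditional densities of $\varphi_y$ given $\varphi_{K'}$ and given $\varphi_{K''}$, at the observed values, differ by a factor at most $e^{CH^2\e}$.
\end{lemma}

\begin{proof}
The walk from $y$ hits $K'\setminus K''$ with probability at most $\e$. By the strong Markov property, the two means differ by at most $2H\e$ and the two variances by at most $2\e$. Both means lie in $[-H,H]$ and both variances in $[1,2]$.
\end{proof}

\subsection{Sprinkling and separated sets}
Since $g\ge\frac12I$, we can write $\varphi=\xi+\zeta$, with $\xi$ i.i.d.\ $N(0,1/2)$ and $\zeta$ an independent Gaussian field. Condition on $\zeta$ and on the set of sites open at level $h$. For $\delta\le1$, these sites stay open at level $h+\delta$ independently, the site $x$ with probability at least
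\begin{equation}\label{sprinkle}
1-C\delta(1+|h|+|\zeta_x|).
\end{equation}

For sets of bounded size that are far apart, a BK inequality holds up to a small error. Put $r(n)=\rad((dn)^{14/c_0})$. The proof is in Section \ref{sec:app}.

\begin{lemma}\label{sep}
Let $h\in[h_*,h_1]$, let $\Omega$ be finite and let $s_0,\dots,s_m\ge n\ge1$. Consider a family of tuples $(A_0,\dots,A_m)$ of subsets of $\Omega$, with $|A_i|\le s_i$ and $\operatorname{dist}(A_i,A_j)>r(s_i)+r(s_j)+1$ for $i\ne j$. Let $\varphi^0,\dots,\varphi^m$ be independent GFFs. Then
\[
\P(\text{some tuple is open})\le2^{m+1}\P(\text{for some tuple, each $A_i$ is open in $\varphi^i$})+C2^{2m}|\Omega|e^{-c(dn)^4}.
\]
\end{lemma}

\section{Volume estimates}\label{sec:vol}

Our first estimate says that a cluster occupies a small part of any given set. Let $\bar\tau=\delta_0+2dD*\tau$. Exploring $\cC(x)$ reveals $w$ with probability at most $\bar\tau(w-x)$.

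\begin{lemma}\label{thin}
Let $\alpha\in(0,1/4]$ and $W=\nm{g*\bar\tau}\alpha$. For every finite non-empty $S$ and $\lambda\ge1$,
\[
\P\big(|\cC\cap S|\ge CdW^2|S|^{2\alpha}\lambda\big)\le e^{-\lambda}.
\]
\end{lemma}

\begin{proof}
By monotone convergence we may restrict all connections to a finite box $\Lambda$.

\emph{Step 1: a covariance inequality.} Let $F$ be a bounded increasing function of $\varphi_\Lambda$. Let $G\in\{0,1\}$ be determined by an exploration $w_1,\dots,w_T$ of $\Lambda$, with filtration $(\mathcal F_t)$. We claim that
\begin{equation}\label{osss}
\operatorname{Cov}(F,G)\le C\sum_w\P(w\text{ is revealed})\,\E[F\varphi_w].
\end{equation}
With $K=\{w_1,\dots,w_{t-1}\}$, put $e_t=g_K(w_t,\cdot)/\sqrt{g_K(w_t,w_t)}$. Then $0\le e_t\le g(w_t-\cdot)$, and $\E[\varphi\mid\mathcal F_t]=\sum_{s\le t}Z_se_s$ with i.i.d.\ standard normal innovations $Z_s$.

Take fresh standard normals $Z'_s$ and set $\varphi^{(t)}=\varphi+\sum_{s\le t\wedge T}(Z'_s-Z_s)e_s$. This is a GFF independent of $\mathcal F_t$. Hence
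\[
\operatorname{Cov}(F,G)=\E\big[G\,(F(\varphi^{(0)})-F(\varphi^{(T)}))\big]\le\sum_t\E\big[|F(\varphi^{(t-1)})-F(\varphi^{(t)})|;\,t\le T\big].
\]
Given $\mathcal F_{t-1}$, the field $\varphi^{(t)}$ arises from the GFF $\varphi^{(t-1)}$ by resampling its coordinate along $e_t$. For increasing $u$ and the normal distribution function $\Phi$,
\[
\E|u(Z)-u(Z')|=2\int\Phi(1-\Phi)\,du\le C\int\Phi'\,du .
\]
So the conditional expectation of the $t$-th term is at most $C\sum_ye_t(y)\E[\partial_yF]$, with derivatives taken as distributions. This is at most $C\sum_yg(w-y)\E[\partial_yF]=C\E[F\varphi_w]$, evaluated at $w=w_t$. This proves \eqref{osss}.

\emph{Step 2: moments.} For $f\ge0$ let $N_f=\sum_{x\in\cC}f(x)$. Fix an integer $k\ge2$, and let $Y$ be the supremum of $\|N_f\|_{L^k}$ over $\nm f{1-2\alpha}\le1$. It is finite because $\Lambda$ is. For such an $f$, put $u=\one_\Lambda(\bar\tau*f)$ and $v=g*u$. Then $\nm v{1-\alpha}\le W$ and $\E N_f\le W$.

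Apply \eqref{osss} with $F=N_f^{k-1}$ and $G=\one_{0\ar x}$, exploring from $x$, and sum against $f(x)$:
\[
\E N_f^k\le\E N_f\,\E N_f^{k-1}+C\,\E[N_f^{k-1}M].
\]
Here $M$ is the conditional expectation of $\sum_wu(w)\varphi_w$ given the exploration of $\cC$.

If that exploration reveals $E$, then $M$ is a Brownian motion evaluated at the stopping time $\langle v,(g|_E)^{-1}v\rangle$. By \eqref{energy}, this time is at most $2v(0)^2+2N_{f'}$, where $f'=2dD*v^2$. Note that $\nm{f'}{1-2\alpha}\le2dW^2$. The inequalities of H\"older and Burkholder--Davis--Gundy give
\[
Y\le W+C\sqrt k\,\big(W+W\sqrt{dY}\big).
\]
As $W\ge1$, it follows that $Y\le CkdW^2$. Take $f=|S|^{-2\alpha}\one_S$ and $k=\lceil\lambda\rceil+1$, and use Markov's inequality.
\end{proof}

We now introduce the bootstrap hypothesis. For $h\in[h_*,h_1]$ it reads
\begin{equation}\label{H}
\chi(h+\delta)\le\frac{2d^{a_1}}\delta\quad\text{for all }\delta\in(0,1],\qquad\qquad\nm{\tau_h}\theta\le2d^{a_5}.\tag{H}
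\end{equation}
If it holds at $h$, it holds on $[h,h_1]$. The parameters are chosen in the following order. The constant $a_1$ is absolute. The constants $a_2,\dots,a_5$ depend only on $a_1$. Then $Q$ is taken large, then $\theta>0$ small, and finally $d$ large.

The breadth-first exploration of $\cC$ reveals $K_0=\{0\}$, and then $K_r$, the union of $K_{r-1}$ with the neighbors of $B(0,r-1)$. The sites of $K_r\setminus K_{r-1}$ have \emph{depth} $r$. The open sites of $K_r$ form $B(0,r)$. Put
\[
H_r=|K_r|+\max_{K_r}|\varphi| .
\]

\begin{lemma}\label{growth}
There is $a_2=a_2(a_1)$ such that, under \eqref{H}, $\P_h(H_r>(dr)^{a_2})\le e^{-(dr)^2}$ for all $r\ge1$. Consequently $\|H_r\|_{L^{24}}\le2(dr)^{a_2}$.
\end{lemma}

\begin{proof}
Outside an event of probability $C(2d+1)^re^{-(dr)^4/4}$, both $|\varphi|$ and $|\zeta|$ are at most $(dr)^2$ on $\B_r$. Let $\delta=(dr)^{-5}$. When $\zeta$ obeys this bound, \eqref{sprinkle} shows that each site of $B(0,r)$ stays connected to $0$ at level $h+\delta$ with conditional probability at least $1/2$. So with conditional probability at least $1/3$, a quarter of them do.

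Now apply Lemma \ref{thin} at level $h+\delta$, with $S=\B_r$, $\alpha=2/(c_0d)$ and $\lambda=(dr)^3$. Here $W\le2d(1+2d\chi(h+\delta))$ and $|S|^{2\alpha}\le(2r+1)^{4/c_0}$ are polynomial in $dr$. Since $|K_r|\le1+2d|B(0,r)|$, the tail bound follows. For the moment bound, use $H_r\le(2d+1)^r+\max_{\B_r}|\varphi|$ on the exceptional event.
\end{proof}

\section{Long open paths do not close up}\label{sec:loop}

Put $n_1=n_0^{1/30}$. This section proves the following estimate.

\begin{proposition}\label{loop}
For any $a_1,a_5,Q$ there is $\theta>0$ such that, for large $d$, \eqref{H} implies the following. For every integer $s\ge n_1$ and every $v$,
\[
\P_h(\text{there is an arm from $0$ to $v$ with length in }[s,2s))\le s^{-Q}.
\]
\end{proposition}

The induction requires a larger class of objects. A \emph{circuit} is a cyclic sequence $\Gamma=(\Gamma_i)$ of distinct sites. An increment $\Gamma_{i+1}-\Gamma_i$ which is not a unit step is a \emph{jump}. A circuit is open if all its sites are open. A path is a circuit with at most one jump.

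\subsection{A geometric lemma}
Given integers $R$ and $t$, a \emph{chord} of $\Gamma$ is a pair of indices at cyclic distance at least $t$ whose sites are within distance $R$.

\begin{lemma}\label{dich}
Let $\Gamma$ be a circuit through $0$ with between $s$ and $2s$ sites and at most $J$ jumps. Suppose that $t$ is large in terms of $J$, that $t^{29}\le s$, and that $2\lceil\log s/\log t\rceil\le J$. Then one of the following holds.
\begin{enumerate}
\item[(a)] Some stretch $\Gamma[i,i+t^3]$ contains no jump, no endpoint of a chord, and not the site $0$.
\item[(b)] For every set $Z$ with $|Z|\le\sqrt s$, there is a circuit made of sites of $\Gamma\setminus Z$, with between $t$ and $t^9$ sites and at most $J$ jumps, all in $\B_{2R}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define \emph{wide} chords in the same way with $2R$ in place of $R$. Take a maximal family $\mathcal M$ of wide chords whose endpoints are pairwise at cyclic distance at least $t$. Let $I$ be the set of indices at cyclic distance less than $t$ from these endpoints, so $|I|\le4t|\mathcal M|$. By maximality every wide chord meets $I$.

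Fix $i\in I$. The indices outside $I$ that form a chord with $i$ are pairwise at cyclic distance less than $t$, since otherwise two of them would form a wide chord. So there are at most $2t$ of them. Hence at most $12t^2|\mathcal M|$ indices are endpoints of chords. If $|\mathcal M|\le s/t^6$, this gives (a).

Suppose $|\mathcal M|>s/t^6$. Cut $\Gamma$ into blocks of between $t^8$ and $2t^8$ consecutive indices. Each block holds at most $3t^7$ endpoints of $\mathcal M$. Delete the blocks that contain a jump or meet $Z$. The remaining blocks, with the members of $\mathcal M$ as edges, form a multigraph with at most $2s/t^8$ vertices and at least
\[
s/t^6-3t^7(\sqrt s+J)\ge s/(2t^6)
\]
edges. It has a subgraph of minimum degree at least $t^2/4\ge t+1$. Counting the vertices of a breadth-first tree shows that this subgraph has a cycle, possibly a loop or a double edge, with at most $2\lceil\log s/\log t\rceil$ edges.

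In each block of this cycle, join the two relevant endpoints along $\Gamma$. Each such segment has at least $t$ steps. Together they form the circuit required in (b).
\end{proof}

\subsection{Proof of Proposition \ref{loop}}
Choose an absolute $\eta\in(0,1/30)$ so small that $t=\lceil s^\eta\rceil$ satisfies
\begin{equation}\label{eta}
\lceil4/\eta\rceil\,t^9\,b(2r(t^9)+1)\le\sqrt s\qquad\text{whenever }t\ge d .
\end{equation}
This is possible because $b(2r(n)+1)\le(dn)^C$. Put
\[
M=(16a_5+48)/\eta,\qquad J=2\lceil60M/c_0+1/\eta\rceil,\qquad\theta=\eta/(256Q).
\]
Let $\beta(s)$ be the supremum, over $U\subset\Z^d$ with $|U|\le J$, of the probability that there is an open circuit through $0$ with between $s$ and $2s$ sites and at most $J$ jumps, all in $U$. We prove by induction that $\beta(s)\le s^{-Q}$ for $s\ge n_1$. We may assume that $Q$ is large. Below, $C'$ may depend on $a_1$ and $a_5$ but not on $Q$.

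For $n_1\le s\le n_0$, fix the number $n$ of sites and the positions and values of the jumps. The remaining steps have a prescribed sum. The count leading to \eqref{count} bounds the total contribution of $n$ by $(J(n+1)d)^Jd^{o(n)-c_0n/2}$. Hence $\beta(s)\le e^{-s}$ in this range.

For $s>n_0$ we distinguish two ranges.
\begin{itemize}
\item \emph{Middle range}, $s\le d^M$: put $t=\lceil n_1\rceil$ and $m=1$.
\item \emph{Upper range}, $s>d^M$: put $t=\lceil s^\eta\rceil$ and $m=\lceil4/\eta\rceil$.
\end{itemize}
In both, Lemma \ref{dich} applies with $R=2r(2s)+1$, and $b(2R)\le s^C$.

Take independent fields $\varphi^0,\dots,\varphi^m$. A \emph{move} leads from $x$ either to a point of $x+(\B_{2R}\cup U\cup-U)$, or to a point of $B(x,2s)$ in one of the fields. Let $X_i$ be the set reachable from $0$ in at most $(4J+8)i$ moves that use only $\varphi^0,\dots,\varphi^{i-1}$. Let $\Omega$ be the set $X_{m+1}$ obtained when all sites are declared open. Then $\log|\Omega|\le C'd\log s$.

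By Lemma \ref{growth}, outside an event of probability $s^{-3Q}$ we have $|X_i|\le s^{C'}$ for all $i\le m$. The error terms from Lemma \ref{sep} below are also at most $s^{-3Q}$.

\medskip
\emph{Case (a).} We first choose $j\in[i+4t,i+t^3]$. In the middle range take $j=i+t^3$.

In the upper range let $S=\{x:\tau(x)>s^{-3Q}\}$. By \eqref{H}, $|S|\le s^{8Q}$. Apply Lemma \ref{thin} with $\alpha=2\theta$, so that $W\le d^{a_5+2}$. Our choices give $CdW^2\le t^{1/8}$ and $|S|^{4\theta}\le t^{1/8}$. Taking $\lambda=t^{1/4}$, we find that outside an event of probability $|\Omega|e^{-t^{1/4}}\le s^{-3Q}$,
\[
|\cC(x)\cap(x+S)|\le t^{1/2}\qquad\text{for all }x\in\Omega .
\]
We can then choose $j$ such that $\Gamma_{j'}-\Gamma_{i'}\notin S$ for all $i'\in[i,i+t]$ and $j'\in[j-t,j]$. Indeed, at most $(t+1)^2t^{1/2}$ values of $j$ are excluded.

Let $A_0$ be $\Gamma$ with the indices strictly between $i$ and $j$ removed. Since the stretch has no chords, every site of $\Gamma[i+t,j-t]$ is at distance more than $R$ from $A_0$. Extend this path along $\Gamma$ in both directions for as long as that remains true, and call the result $A_1$. The ends of $A_1$ are within $R+1$ of $A_0$.

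Apply Lemma \ref{sep} to the pairs $(A_0,A_1)$ that can arise in this way. If $A_0$ is open in $\varphi^0$, both ends of $A_1$ lie in $X_1$. For given ends, an admissible $A_1$ is open in $\varphi^1$ with probability at most $s^{-3Q}$. In the upper range this holds because its displacement is not in $S$. In the middle range it follows from \eqref{count}, since its length is in $[2t,t^3]$. So case (a) has probability at most $s^{C'-3Q}$.

\medskip
\emph{Case (b).} Using \eqref{eta} in the upper range, choose successively circuits $A_1,\dots,A_m$ as in (b), at mutual distance more than $2r(t^9)+1$. Put $Z_i=A_i+\B_R$ and $A_0=\Gamma\setminus\bigcup_iZ_i$. Number the circuits in the order in which $\Gamma$, followed from $0$, first enters the sets $Z_i$.

Apply Lemma \ref{sep} to these tuples. We claim that if each $A_i$ is open in $\varphi^i$, then $A_i$ meets $X_i$ for all $i\ge1$. Let $y$ be the first site of $\Gamma$ in $Z_i$. Let $y'$ be the last site before it in some $Z_j$ with $j<i$, or $0$ if there is none. The sites strictly between $y'$ and $y$ belong to $A_0$, so $2J+3$ moves lead from $y'$ to $y$. Also $2J+2$ moves lead from any site of $A_j$ to $y'$, and one move leads from $y$ to $A_i$. The claim follows by induction on $i$.

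The set $X_i$ is independent of $\varphi^i$. On $\{|X_i|\le s^{C'}\}$, the conditional probability that $\varphi^i$ has a suitable open circuit meeting $X_i$ is at most
\[
s^{C'}\,b(2R)^J\sum_{k\ge0:\ 2^kt\le t^9}\beta(2^kt).
\]
In the middle range the sum is at most $2e^{-t}$. In the upper range it is at most $2t^{-Q}$ by the induction hypothesis, and $t^{-Qm}\le s^{-4Q}$. So case (b) also has probability at most $s^{C'-3Q}$.

For large $Q$ the two cases together give $\beta(s)\le s^{-Q}$. \qed

\section{Comparison of disjoint and independent arms}\label{sec:bk}

Let $\cP_1,\dots,\cP_k$ be families of paths starting at $0$. For an integer $\ell$ and a site $w$, put
\begin{align*}
q_i^\ell(w)={}&\one\{\text{some $\gamma\in\cP_i$ of length at most $2\ell^2$ ends at $w$}\}\\
&+\P_h(\text{some $\gamma\in\cP_i$ visits $w$ within $2\ell^2$ steps and is open from $w$ onwards}).
\end{align*}
For example, if all paths of $\cP_i$ end at $x$, then $q_i^\ell(w)\le\tau^+(x-w)$.

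\begin{proposition}\label{BK}
There is $a_4=a_4(a_1)$ such that the following holds under \eqref{H}. There is a measure $\kappa$ on pairs $(\ell,Y)$, with $\ell\ge1$ and $Y\subset\Z^d$ finite and non-empty, such that $\int(\ell|Y|)^{10}d\kappa\le d^{a_4}$ and, for all families $\cP_1,\dots,\cP_k$,
\begin{equation}\label{bk}
\P_h(\text{there are disjoint arms }\gamma_i\in\cP_i,\ i\le k)\le\int\prod_{i=1}^k\sum_{w\in Y}q^\ell_i(w)\,d\kappa .
\end{equation}
Moreover,
\begin{equation}\label{smooth}
\tau\le\sigma+(\sigma'+\sigma'')*\tau,
\end{equation}
where $\sigma,\sigma',\sigma''\ge0$ satisfy $\|\sigma\|_1,\|\sigma'\|_1\le d^{a_4}$ and $\|\sigma''\|_1\le d^{-a_1-a_4-3}$, and $\sigma'$ is as in Lemma \ref{young} with $j\ge n_0^{1/4}$.
\end{proposition}

\begin{proof}
\emph{Step 1: the last bad scale.} Put $a_3=20a_2+20$ and $\rho_n=\rad((dn)^{a_3/c_0})$. Then $g(x)\le(dn)^{-a_3}$ when $|x|\ge\rho_n$. Let $L_0\in[n_0^{1/3},2n_0^{1/3})$ and $L_1\in(n_0/2,n_0]$ be powers of two. A power of two $L\ge L_0$ is \emph{bad} if one of the following occurs.
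\begin{enumerate}
\item[(i)] $H_{24L}>(24dL)^{a_2}$.
\item[(ii)] $B(0,24L)$ contains a path with length in $[L,2L)$ whose ends are within distance $\rho_L+2$.
\item[(iii)] $L=L_1$, and some arm from $0$ with length in $[L_0,L_1]$ ends at a point with fewer than $n_0^{1/4}$ non-zero coordinates.
\end{enumerate}
This event is determined by the exploration of $K_{24L}$.

Lemma \ref{growth} bounds the probability of (i). By \eqref{count}, (iii) has probability at most $\sum_{n\ge L_0}d^{2n_0^{1/4}-c_1n}\le e^{-L_0}$. For (ii), sum over the starting point of the path and translate it to $0$. Cauchy--Schwarz and Proposition \ref{loop} give the bound $\|H_{24L}\|_{L^2}(b(\rho_L+2)L^{-Q})^{1/2}$. Since $d\le L^{6/c_0}$, for large $Q$ we get
\begin{equation}\label{bad}
\P(L\text{ is bad})\le L^{-Q/3}.
\end{equation}

Let $L$ be the largest bad scale, or $L_0/2$ if there is none, and put $\ell=24L$. As no larger scale is bad, we have two properties. The first is
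\begin{equation}\label{P1}
H_r\le(2dr)^{a_2}\qquad\text{for all }r\ge\ell .
\end{equation}
The second is:

\smallskip
\noindent$(*)$ \emph{If an open circuit has $n\ge\ell$ sites and at most one jump, and meets $B(0,11n)$, then it does have a jump, of size more than $\rho_{n/3}+2$.}
\smallskip

To see this, cut the circuit at its jump, or anywhere if it has none. Then use (ii) for the largest power of two not exceeding $n-1$.

We will produce circuits by the following observation. Let $\Sigma$ be a finite connected open set. Let $P$ be a sequence of open sites from $\Sigma$ to $\Sigma$ with $n$ steps, at most one of them a jump. Assume its sites are distinct, except possibly the last. Some piece of $P$ between consecutive visits to $\Sigma$ has at least $n/|\Sigma|$ steps. Closing it inside $\Sigma$ gives an open circuit that meets $\Sigma$ and has at least $n/|\Sigma|$ sites. Its only possible jump is that of $P$. We call this \emph{closing $P$ through $\Sigma$}.

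\medskip
\emph{Step 2: arms leave the explored region for good.} Put $R=\rho_{\ell/3}$, $Z=K_\ell+\B_R$ and $Y=K_\ell+\B_{R+1}$. We claim that an arm $\gamma$ from $0$ can visit $Z$ only at times $n<2\ell^2$.

If $\gamma_n\in Z$, then $\gamma_n$ is within $R+1$ of some $z\in B(0,\ell)$. Follow $\gamma[0,n]$, jump to $z$, and close through a geodesic from $0$ to $z$. If $n\ge\ell(\ell+1)$, the resulting circuit contradicts $(*)$. This proves the claim.

Now let $\gamma_i\in\cP_i$ be disjoint arms. An arm ending in $Z$ is therefore short, and is accounted for by the first term of $q_i^\ell$. For each other arm, let $w_i\in Y\setminus Z$ be the site following its last visit to $Z$. Let $\gamma_i^\circ$ be its part up to $w_i$, which has at most $2\ell^2$ steps. Explore the cluster of $w_i$ in $Z^c$ breadth-first, starting with $w_i$ at depth $0$. Call this exploration $E_i$. It eventually reveals the rest of $\gamma_i$.

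\medskip
\emph{Step 3: the explorations stay apart.} Let $y$ have depth $r$ in $E_i$. Let $z$ be a site of $K_\ell$, or a site of depth at most $r$ in some $E_j$ with $j\ne i$. With $t=\ell^4+r$, we claim that
\begin{equation}\label{apart}
g(y-z)\le(dt^{1/4}/20)^{-a_3}.
\end{equation}
Let $y'$ and $z'$ be the open sites from which $y$ and $z$ were discovered, or these sites themselves at depth $0$. Let $P_i\subset Z^c$ be the exploration path from $w_i$ to $y'$. If $z\in E_j$, define $P_j$ in the same way.

Suppose first that $z\in E_j$. If $P_i$ and $P_j$ are disjoint, go along $P_i$, jump to $z'$, and go back along $P_j$. Otherwise take a path from $w_i$ to $w_j$ in their union. In either case, stop at the first visit to $\gamma_j^\circ$, and keep only the part after the last visit to $\gamma_i^\circ$. The ends of this part lie outside $B(0,\ell)$. Together with the two arms it forms a circuit through $0$ with at least $2\ell$ sites. By $(*)$, the paths $P_i$ and $P_j$ are disjoint and $|y-z|>R$.

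If $z\in K_\ell$, then $|y-z|>R$ because $y\notin Z$. This proves \eqref{apart} for $r\le\ell^4$.

Let $r>\ell^4$. Let $P$ consist of $P_i$, the jump to $z'$ and, if $z\in E_j$, the reversal of $P_j$. Let $\Sigma$ be the union of $\gamma_i^\circ$ with $\gamma_j^\circ$, or with a geodesic from $0$ to $z'$ if $z\in K_\ell$. Then $|\Sigma|\le5\ell^2$ and $\Sigma\subset B(0,2\ell^2)$. Closing $P$ through $\Sigma$ gives a circuit with at least $\sqrt r/5\ge\ell^2/5$ sites. By $(*)$, $|y-z|>\rho_{\sqrt r/15}$, and \eqref{apart} follows.

\medskip
\emph{Step 4: decoupling.} Fix a value of $\ell$ and condition on the exploration of $K_\ell$. Fix also the set of arms not ending in $Z$ and the sites $w_i$. Run the explorations $E_i$ together, in order of depth. Stop $E_i$ once it has found an open terminal segment of a path of $\cP_i$ that visits $w_i$ within $2\ell^2$ steps.

On our event, the outcome satisfies \eqref{apart}. Moreover, everything revealed up to depth $r$ lies in $K_{2\ell^2+r}$. So by \eqref{P1}, the number of revealed sites and their absolute values are at most $(2dt)^{a_2}$.

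For any outcome with these properties, apply Lemma \ref{forget} at each step. Take for $K'$ everything revealed so far, and for $K''$ the earlier sites of the same exploration. The conditional density of the outcome is then at most the product of the densities of the $E_i$ in independent unconditioned GFFs, multiplied by
\[
\exp\Big(C\sum_{t\ge\ell^4}(2dt)^{4a_2}(dt^{1/4}/20)^{-a_3}\Big)\le e .
\]
In an unconditioned GFF, $E_i$ succeeds with probability at most the second term of $q_i^\ell(w_i)$. Summing over our choices gives \eqref{bk}, with
\[
\kappa(\{(\ell,Y)\})=e\,\P\big(\ell/24\text{ is bad},\ H_\ell\le(2d\ell)^{a_2},\ K_\ell+\B_{R+1}=Y\big).
\]
The first condition is omitted for the smallest value $\ell_0=12L_0$.

On the support of $\kappa$ we have $\ell|Y|\le(d\ell)^{a}$, with $a$ depending only on $a_1$. So $\ell_0$ contributes at most $d^{a_4}/2$ to $\int(\ell|Y|)^{10}d\kappa$, for a suitable $a_4(a_1)$. By \eqref{bad}, the other values contribute at most $d^{-a_1-a_4-3}$ when $Q$ is large.

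Finally take $k=1$ and the paths from $0$ to $x$. Put $\sigma=\int\one_Y\,d\kappa$ and $\sigma''=\int_{\ell>\ell_0}\one_Y\,d\kappa$. If there is no bad scale, then $w_1$ ends an arm with length in $[\ell_0,2\ell_0^2]\subset[L_0,L_1]$. By (iii), it has at least $n_0^{1/4}$ non-zero coordinates. So \eqref{smooth} holds with $\sigma'$ the restriction of $\sigma$ to such points. The construction respects the symmetries of the lattice.
\end{proof}

\section{Differential inequalities and the bootstrap}\label{sec:boot}

Let $\mathfrak n$ be the standard normal density. For an increasing event $A$ of the open set, put
\[
\Piv_A(z)=\E[\mathfrak n(h-D\varphi_z);\,z\text{ is pivotal for }A].
\]
If $A$ depends on finitely many sites, then $-\partial_h\P_h(A)=\sum_z\Piv_A(z)$. The normal hazard rate at $u$ is at most $C(1+u_+)$, so
\begin{equation}\label{haz}
\Piv_A(z)\le C\,\E[1+(h-D\varphi_z)_+;\,z\text{ is open and pivotal for }A].
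\end{equation}

Exhaust $\Z^d$ by boxes and let $h_*\le h<h'\le h_1$. Fatou's lemma and translation invariance give
\begin{equation}\label{russo}
\chi(h)\ge\chi(h')+\int_h^{h'}\sum_{x,y}\Piv_{x\ar y}(0)\,du,
\end{equation}
where the integrand is taken at level $u$. In the other direction, an open pivotal site for $0\ar x$ has disjoint arms to $0$ and $x$. The weight in \eqref{haz} is decreasing, so FKG gives
\[
\tau_h(x)-\tau_{h'}(x)\le d\int_h^{h'}\sum_z\P_u(z\text{ has disjoint arms to $0$ and $x$})\,du .
\]
By \eqref{bk}, the sum is at most $(\mu*\tau^+*\tau^+)(x)$ for some $\mu\ge0$ of mass at most $d^{a_4}$. Thus, if \eqref{H} holds at $h$, then for every $\alpha\in[0,1)$,
\begin{equation}\label{upper}
\nm{\tau^+_h}\alpha\le\nm{\tau^+_{h'}}\alpha+d^{a_4+1}\int_h^{h'}\nm{\tau^+_u*\tau^+_u}\alpha\,du .
\end{equation}

\subsection{Gluing two clusters}
The exponent in the next lemma does not depend on those in \eqref{H}. We take it as our $a_1$.

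\begin{lemma}\label{glue}
There is an absolute constant $a$ such that, whatever $a_1$ and $a_5$ are, \eqref{H} at a level $h>h_*$ implies $\sum_{x,y}\Piv_{x\ar y}(0)\ge d^{-a}\chi^2$ for large $d$.
\end{lemma}

\begin{proof}
Let $R_0$ be a large absolute constant and $v=(R_0,0,\dots,0)$. Let $S$ be the lattice segment from $0$ to $v$.

\emph{Step 1: two distinct clusters.} Explore breadth-first the cluster $\cC^1$ of $0$ and the cluster $\cC^2$ of $v$, in two independent GFFs. In this proof $H_r$ is the sum of the two corresponding quantities. Let $g_r$ be the largest value of $g(y-z)$ over sites $y,z$ of the two explorations whose larger depth is $r$, or $0$ if there are none. Put $\Xi=\sum_{r\ge0}H_r^4g_r$.

Lemma \ref{restart} and $\chi\ge d^{-5}$ give
\[
\E[|\cC^1||\cC^2|\,\Xi]\le d^{13}\chi^2\sum_r\|H_r\|_{L^{24}}^{12}\|g_r\|_{L^2}.
\]
For $r<R_0/3$ we have $g_r\le d^{-c_0R_0/6}$. For larger $r$, a given site has depth $r$ with probability at most $2d\varpi_{r-1}$. By independence,
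\[
\E g_r^2\le4d\,\varpi_{r-1}\,\|g\|_2^2\,\E H_r .
\]

For $r$ below any fixed $r_1$ we have $\|H_r\|_{L^{24}}\le d^2$ when $d$ is large. Indeed, $24$ geodesics from $0$ form a connected set of at most $24r+1$ sites. There are at most $(2ed)^n$ connected sets of size $n$ containing $0$. So \eqref{set} gives $\E|B(0,r)|^{24}\le d^{o(1)}$.

Hence, by \eqref{count}, the terms with $r\le r_1$ add up to at most $d^{-15}$, for an absolute choice of $R_0$. For $r>r_1$ use Lemma \ref{growth}, with \eqref{count} when $r\le n_0$ and Proposition \ref{loop} when $r>n_0$. These terms add up to at most $d^{-15}$ if $r_1$ and $Q$ are large in terms of $a_2$. Markov's inequality now gives $\E[|\cC^1||\cC^2|;\,\Xi\le d^{-1}]\ge\chi^2/2$.

If $\Xi\le d^{-1}$, the two revealed sets are disjoint. By Lemma \ref{forget}, such an outcome has density at least $e^{-1}$ times as large when both explorations are run in a single GFF. So the events $\mathcal E_{xy}=\{x\ar0,\ y\ar v,\ 0\not\ar v\}$ satisfy
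\[
\sum_{x,y}\P(\mathcal E_{xy})\ge\chi^2/(2e).
\]

\emph{Step 2: the field near $S$ is not too low.} Let $\mathsf G$ be the event that for all $z\in S$,
\[
\varphi_z\ge-\sqrt d\qquad\text{and}\qquad\sum_{w\notin S}D(w-z)\varphi_w\ge-1 .
\]
It is increasing, and $\P(\mathsf G^c)\le e^{-d^{c_0}/3}$ by Lemma \ref{heat}. The event $\mathcal E_{xy}$ implies the increasing event $\mathcal E^+_{xy}$ that there are disjoint open paths from $0$ to $x$ and from $v$ to $y$. If in addition $S$ is open, some $z\in S$ has disjoint arms to $x$ and $y$. By FKG, used twice, and \eqref{bk},
\[
\sum_{x,y}\P(\mathcal E_{xy}\cap\mathsf G^c)\le\P(\mathsf G^c)\,d^{5|S|}\,|S|\,d^{a_4}(1+\chi)^2=o(\chi^2).
\]

\emph{Step 3: opening the segment.} List $S$ as $z_1,z_2,\dots$. On $\mathcal E_{xy}$ there is an $i$ such that $z_i$ is closed, and is pivotal for $x\ar y$ once $z_1,\dots,z_{i-1}$ are declared open.

On $\mathsf G$ we have $D\varphi_z\ge-2$ for $z\in S$. So given all other values, $z$ is open with probability at least $d^{-5}$, and the density of $\varphi_z$ at $h$ is at least $d^{-5}$ times the probability that $z$ is closed. Resampling a site of $S$ to be open preserves $\mathsf G$. Resampling $z_1,\dots,z_{i-1}$ in turn, we obtain
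\[
\P(\mathcal E_{xy}\cap\mathsf G)\le d^{5|S|}\sum_{z\in S}\Piv_{x\ar y}(z).
\]
Sum over $x,y$ and take $a=5|S|+1$.
\end{proof}

\subsection{Closing the bootstrap}

\begin{proposition}\label{boot}
With $a_5=2a_1+5a_4+6$, and for large $d$, \eqref{H} holds on all of $[h_*,h_1]$.
\end{proposition}

\begin{proof}
Lemma \ref{restart} with $K=\{0\}$ gives $\chi(h_1)\le d^{-1}(1+\chi(h_1))$. As $\chi(h_1)$ is finite, it is at most $1$. So \eqref{H} holds at $h_1$.

Let $h$ be the infimum of the levels in $[h_*,h_1]$ where \eqref{H} holds. By monotone convergence it holds at $h$. Suppose that $h>h_*$. We show that both bounds then hold with a factor $2$ to spare.

By \eqref{russo} and Lemma \ref{glue}, $1/\chi$ grows at rate at least $d^{-a_1}$ on $[h,h_1]$. Together with $\chi(h_1)\le1$, this gives
\begin{equation}\label{imp1}
\chi(h+\delta)\le d^{a_1}/\delta,\qquad\delta\in(0,1].
\end{equation}

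Next let $N(u)=\nm{\tau_u^+}{\theta/2}$. Use \eqref{smooth} on one factor of $\tau^+*\tau^+$ and apply Lemma \ref{young}. Since $\mathsf A(\theta/4)^{n_0^{1/4}}$ is smaller than any power of $d$,
\begin{align*}
\nm{\tau_u^+*\tau_u^+}{\theta/2}&\le2d^{a_4}N(u)+2d^{-a_1-a_4-3}\nm{\tau_u^+}{\theta/4}^2\\
&\le\big(2d^{a_4}+2d^{-a_1-a_4-3}(1+\chi(u))\big)N(u).
\end{align*}
Put $u_1=\min(h+d^{-2a_4-2},h_1)$. Then $N(u_1)\le1+\chi(u_1)\le3d^{a_1+2a_4+2}$. By \eqref{upper} and \eqref{imp1}, for $h<u\le u_1$,
\[
N(u)\le N(u_1)+\int_u^{u_1}\Big(2d^{2a_4+1}+\frac1{4(u'-h)}\Big)N(u')\,du' .
\]
Gronwall's lemma gives $N(u)\le2N(u_1)(u-h)^{-1/4}$. Now use \eqref{upper} with $\alpha=\theta$:
\begin{equation}\label{imp2}
\nm{\tau_h}\theta\le1+\chi(u_1)+d^{a_4+1}\int_h^{u_1}N(u)^2\,du\le d^{a_5}.
\end{equation}

Above $h_*$ clusters are finite and $\chi<\infty$, so $\chi$ and $\nm\tau\theta$ are continuous there. Hence \eqref{imp2} gives the second part of \eqref{H} at $h-\e$ for small $\e>0$. The first part follows from \eqref{imp1} when $\delta\ge2\e$, and from $\chi(h-\e)\le d^{a_1}/\e$ when $\delta<2\e$. This contradicts the definition of $h$.
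\end{proof}

Proposition \ref{BK} therefore holds for all $h\in[h_*,h_*+1]$. This proves Theorem \ref{BKintro}.

\subsection{Susceptibility and volume}\label{sec:thermo}
From now on $d\ge d_0$ is fixed, and the constants in $\lesssim$ and $\asymp$ may depend on $d$. The remaining sections need the following input.

\begin{lemma}\label{thermo}
We have $\chi(h_*+\e)\asymp1/\e$ for $\e\in(0,1]$, and $\P_{h_*}(|\cC|\ge n)\asymp n^{-1/2}$ for $n\ge1$.
\end{lemma}

\begin{proof}
The upper bound on $\chi$ is part of \eqref{H}. Lemma \ref{ent} with a constant shift gives, for any event $A$ certified by the exploration of $\cC$,
\begin{equation}\label{shift}
\P_{h_*}(A)\le2\P_{h_*+\e}(A)+C\e .
\end{equation}
Take $A=\{|\cC|\ge n\}$ and $\e=n^{-1/2}$. Markov's inequality gives $\P_{h_*}(|\cC|\ge n)\lesssim n^{-1/2}$.

If $0\ar x$ and $0\ar y$, some site has disjoint arms to $0$, $x$ and $y$. So \eqref{bk} gives
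\begin{equation}\label{tree}
\E_h|\cC|^2\lesssim(1+\chi(h))^3,\qquad h\in[h_*,h_*+1].
\end{equation}

We next show that $\chi(h_*)=\infty$. Suppose not. Explore $\cC$ until it is exhausted or $n$ sites are revealed. Let $\e_n(h)$ be the expectation of the factor $CdH^2|K|^{3/2}$ from Lemma \ref{restart}, on the event that $\cC$ is not exhausted. By \eqref{tree}, this event has probability $O(n^{-2})$ at $h_*$. Also $H\le n^{1/10}$ outside an event of stretched exponentially small probability. Hence $\e_n(h_*)\to0$.

For fixed $n$, $\e_n$ is continuous in $h$. So $\e_n(h)\le1/2$ for some $n$ and some $h<h_*$. At this level Lemma \ref{restart} gives $\chi_\Lambda\le n+\frac12(1+\chi_\Lambda)$ for all finite $\Lambda$. Thus $\chi(h)<\infty$, contrary to the definition of $h_*$.

By \eqref{upper} with $\alpha=0$, the function $1/(1+\chi)$ is Lipschitz on $(h_*,h_*+1]$. It tends to $0$ at $h_*$, so $\chi(h_*+\e)\gtrsim1/\e$. By \eqref{tree},
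\[
c/\e\le\chi(h_*+\e)\le\E_{h_*}[|\cC|\wedge n]+C\e^{-3}/n .
\]
Taking $\e$ to be a large multiple of $n^{-1/2}$ gives $\E_{h_*}[|\cC|\wedge n]\gtrsim\sqrt n$. On the other hand, $\E_{h_*}[|\cC|\wedge n]\le C\sqrt{\delta n}+n\P_{h_*}(|\cC|\ge\delta n)$ for all $\delta\in(0,1)$. A small $\delta$ gives the lower bound on the tail.
\end{proof}

\section{Intrinsic one arm exponent}\label{sec:arm}

In this section we prove \eqref{chem}. Let $\pi_h(r)$ be the probability that there is an arm from $0$ of length at least $r$. This dominates the probability that $\partial B(0,r)\ne\emptyset$, and it is monotone in $h$. For the family of paths of length at least $r$, considering separately $2\ell^2\le r/2$ and $2\ell^2>r/2$ shows that
\begin{equation}\label{qlong}
q^\ell(w)\le\pi_h(r/2)+8\ell^2/r .
\end{equation}

\begin{proposition}\label{onearm}
$\pi_{h_*}(r)\lesssim1/r$.
\end{proposition}

\begin{proof}
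Let $A\ge1$ be a large constant, $r\ge20A$ and $h=h_*+A/r$. Then $1+\chi(h)\lesssim r/A$.

Let $\chi_s$ be the expected number of endpoints of arms from $0$ of length at least $s$, at level $h$. Every site of such an arm has disjoint arms to its two ends. So \eqref{bk} gives $\chi_s\lesssim(1+\chi)^2/s$. For the family of paths of length at least $r/4$ ending at $x$, it follows as in \eqref{qlong} that
\[
\sum_xq^\ell(w)\lesssim\ell^2(1+\chi)^2/r .
\]

An arm from $0$ of length at least $r$ has at least $r/5$ sites with index in $[r/4,r/2]$. Each of them has an arm to $0$ of length at least $r/4$, and a disjoint arm of length at least $r/2$. Summing \eqref{bk} over this site and using \eqref{qlong},
\[
r\,\pi_h(r)\lesssim\frac{(1+\chi)^2}r\Big(\pi_h(r/4)+\frac1r\Big).
\]
Together with \eqref{shift}, this gives
\[
r\,\pi_{h_*}(r)\le CA+CA^{-2}\,\frac r4\,\pi_{h_*}(r/4),
\]
with $C$ independent of $A$. Choose $A$ with $CA^{-2}\le1/2$ and iterate.
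\end{proof}

\begin{proposition}\label{ball}
$\E_{h_*}|B(0,r)|\lesssim r$.
\end{proposition}

\begin{proof}
Let $V(h)=\E_h|B(0,r)|$ for $h\in[h_*,h_*+1/r]$. Apply \eqref{haz} to the events $\{x\in B(0,r)\}$, and split according to whether $D\varphi_z\ge-t$.

All open pivotal sites lie on one geodesic. So the terms with $D\varphi_z\ge-t$ contribute $O((1+t)rV)$. For the other terms, bound pivotality by the existence of disjoint arms of length at most $r$ from $z$ to $0$ and $x$. By FKG and \eqref{bk}, they contribute $O(e^{-t^2/4}(1+V)^2)$.

Put $y=2+V/r$ and $t=2\sqrt{\log y}$. We obtain $-y'\lesssim r\,y\log y$. Hence $\log\log y$ changes by $O(1)$ on our interval. At its right end $V\le\chi\lesssim r$.
\end{proof}

For the lower bounds in \eqref{chem}, work at $h_*$. If $\partial B(0,r)$ is empty, then $\cC=B(0,r)$. Therefore, for $A\ge 1$ and $\delta r^2\ge1$,
\begin{align*}
\P(\partial B(0,r)\ne\emptyset)&\ge\P(|\cC|\ge Ar^2)-\frac{\E|B(0,r)|}{Ar^2}\ge\frac c{\sqrt A\,r}-\frac C{Ar},\\
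\E|B(0,r)|&\ge\E[|\cC|\wedge\delta r^2]-\delta r^2\pi_{h_*}(r)\ge c\sqrt\delta\,r-C\delta r .
\end{align*}
Taking $A$ large and $\delta$ small completes the proof of \eqref{chem}. \qed

\section{Random walk on the incipient infinite cluster}\label{sec:iic}

Let $\cW_r$ be the set of sites that have two disjoint arms of length at least $r$.

\begin{lemma}\label{two}
Every IIC measure satisfies $\E_\infty|B(0,r)|\lesssim r^2$ and $\P_\infty(0\in\cW_r)\lesssim1/r$.
\end{lemma}

\begin{proof}
Work at $h_*$. Let $\cG$ contain each site independently with probability $1/n$, independently of $\varphi$. A cluster of size at least $n$ meets $\cG$ with probability at least $1-1/e$. By Lemma \ref{thermo}, for any $F(\varphi)\ge0$,
\[
\E[F\mid|\cC|\ge n]\lesssim\sqrt n\,\E[F;\,0\ar\cG].
\]
We apply \eqref{bk} for each realization of $\cG$, with one family consisting of the paths that end in $\cG$. The average over $\cG$ of the corresponding $q^\ell(w)$ is at most $1/n+\E[|\cC|\wedge n]/n\lesssim n^{-1/2}$.

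Suppose that $y\in B(0,r)$ and $0\ar\cG$. Follow an open path from $\cG$ until it meets a geodesic from $0$ to $y$. The meeting point has three disjoint arms: two of length at most $r$, to $0$ and $y$, and one to $\cG$. By \eqref{bk} and Proposition \ref{ball}, $\E[|B(0,r)|;\,0\ar\cG]\lesssim r^2n^{-1/2}$.

Suppose that $0\in\cW_r$ and $0\ar\cG$. Follow an open path from $\cG$ until it meets one of the two arms, and continue along that arm to $0$. This gives an arm to $\cG$ disjoint from the other long arm. By \eqref{bk}, \eqref{qlong} and Proposition \ref{onearm}, this has probability $O(r^{-1}n^{-1/2})$.

Both $|B(0,r)|$ and $\{0\in\cW_r\}$ depend on finitely many sites, so the bounds pass to the limit.
\end{proof}

\begin{proof}[Proof of \eqref{iic}]
We may assume $r\ge20$. The upper bound on the volume follows from Lemma \ref{two} and Markov's inequality. Put $N=|\cW_{r/4}\cap B(0,r/2)|$. We claim that for every $v>0$,
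\begin{equation}\label{mtp}
\E_\infty[N;\,|B(0,r)|\le v]\le v\,\P_\infty(0\in\cW_{r/4})\lesssim v/r .
\end{equation}
Let each site $x$ with $|B(x,r)|\le v$ send a unit of mass to every site of $\cW_{r/4}\cap B(x,r/2)$. If $z$ receives mass from $x$, then all sites sending mass to $z$ lie in $B(z,r/2)\subset B(x,r)$. So $z$ receives at most $v$.

Under $\P_{h_*}(\,\cdot\mid|\cC|\ge n)$, the origin sends and receives the same expected mass. This follows from translation invariance, because mass moves only inside clusters. The transport is local and bounded, so the identity passes to $\P_\infty$. This proves \eqref{mtp}.

Since $\cC$ is infinite, it contains a geodesic of length $r$ from $0$. Its sites with index in $[r/4,r/2]$ lie in $\cW_{r/4}$, so $N\ge r/5$. Taking $v=r^2/\lambda$ in \eqref{mtp} gives
\[
\P_\infty(|B(0,r)|\le r^2/\lambda)\lesssim1/\lambda .
\]

For the resistance, let $j\in[r/4,r/2]$ be an integer. Let $\Pi_j$ be the set of edges from $\partial B(0,j)$ to $\partial B(0,j+1)$ which start an open path that reaches $\partial B(0,r)$ without returning to $B(0,j)$. These sets are disjoint. Each separates $0$ from $\partial B(0,r)$, as one sees from the last visit of a path to $\partial B(0,j)$. The inner endpoint of an edge of $\Pi_j$ lies in $\cW_{r/4}$, so $\sum_j|\Pi_j|\le2dN$. The inequalities of Nash-Williams and Cauchy--Schwarz give
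\[
R_{\rm eff}(0,\partial B(0,r))\ge\sum_j\frac1{|\Pi_j|}\ge\frac{r^2}{50dN}.
\]
So the resistance is below $r/\lambda$ only if $N\ge\lambda r/(50d)$. By \eqref{mtp} with $v=\sqrt\lambda\,r^2$, and the upper bound on the volume, this has probability $O(\lambda^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{AO}]
We use the criterion of Barlow, J\'arai, Kumagai and Slade \cite[Theorems 1.5 and 1.6]{BJKS}, as in \cite{KN}. Consider a random rooted graph that is infinite, connected and of bounded degree. Suppose that for some $q>0$, all large $r$ and all $\lambda\ge1$, the event in \eqref{iic} has probability at least $1-C\lambda^{-q}$. The criterion states that the three limits in Theorem \ref{AO} then hold almost surely. By \eqref{iic}, it applies with $q=1/2$.
\end{proof}

\section{Appendix}\label{sec:app}

\subsection{Proof of Lemma \ref{heat}}
At a uniformly chosen frequency, $\hat D$ is the average of $d$ independent copies of $\cos U$, with $U$ uniform on $[0,2\pi]$. For $\lambda>0$ we have $\E e^{\lambda\cos U}\le\min(e^{\lambda^2/4},e^\lambda\lambda^{-1/2})$. Chernoff's bound, with $\lambda=2t$ or $\lambda=1/(1-t)$, gives $\P(|\hat D|\ge t)\le2(1-t^2)^{cd}$ for $t\in[0,1)$. Hence
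\[
\|D^n\|_\infty\le\E|\hat D|^n\le2\binom{cd+n/2}{n/2}^{-1}.
\]
Also $\binom{n+d}n\le b(n)\le\binom{n+d}n^2$. The logarithms of both binomial coefficients are of order $(n\wedge d)\log(1+\frac{n\vee d}{n\wedge d})$. So $\|D^n\|_\infty\le b(n)^{-2c_0}$ for an absolute $c_0\in(0,1/2]$.

For fixed $\alpha>0$, dominated convergence shows that $\sum_{n\ge1}b(n)^{-\alpha}\to0$ as $d\to\infty$. This gives the bound on the tail sum, and hence the pointwise bounds on $g$. The bounds on the norms follow from $\nm{D^n}\alpha\le\|D^n\|_\infty^\alpha$, together with $b(n)\ge(1+n/d)^d$ for the last one. \qed

\subsection{Proof of Lemma \ref{young}}
Beckner's theorem \cite{Be} states that on $\mathbb R^j$, $\nm{F*F'}{2\alpha}\le\mathsf A^j\nm F\alpha\nm{F'}\alpha$, with $\mathsf A=\mathsf A(\alpha)<1$.

Given $f,f'$ on $\Z^j$, let $F,F'$ be their extensions that are constant on unit cubes. The integral of $F*F'$ over $x+[0,1)^j$ equals $(\nu*f*f')(x)$, where $\nu$ is uniform on $\{0,1\}^j$. By Jensen's inequality, $\nm{\nu*f*f'}{2\alpha}\le\mathsf A^j\nm f\alpha\nm{f'}\alpha$ on $\Z^j$.

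Let $v\in\Z^d$ have exactly $j$ non-zero coordinates. The uniform measure on its sign changes is a translate of a copy of $\nu$, carried by the subgroup $\mathbb H\cong\Z^j$ generated by the vectors $2v_ie_i$. Split $f$ and $f'$ into their restrictions to cosets of $\mathbb H$, and apply the previous bound to each pair of cosets. Minkowski's inequality and the ordinary Young inequality on $\Z^d/\mathbb H$ then give the same bound on $\Z^d$. Finally, $\sigma/\|\sigma\|_1$ is a mixture of such uniform measures. \qed

\subsection{Proof of Lemma \ref{sep}}
Let $\omega^j_e$ be independent standard normals, indexed by $j\ge0$ and the edges $e$ of $\Z^d$. The field $\psi^j_x=(2d)^{-1/2}\sum_{e\ni x}\omega^j_e$ has covariance $I+D$. So $\varphi=\sum_jD^j\psi^j$ is a GFF.

Let $\varphi^{\le r}$ be the sum over $j\le r$. Then $\varphi^{\le r}_x$ is an increasing function of finitely many variables, attached to edges with an endpoint within distance $r$ of $x$. By Lemma \ref{heat}, $\varphi_x-\varphi_x^{\le r(s)}$ has variance at most $(ds)^{-14}$.

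Put $\delta_i=(ds_i)^{-5}$. Up to the stated error, if a tuple is open then $\varphi^{\le r(s_i)}\ge h-\delta_i$ on $A_i$ for every $i$. For a given tuple, these $m+1$ increasing events depend on disjoint sets of variables.

Now replace the variables, one at a time, by $m+1$ independent copies, the $i$-th copy being used for $A_i$. Fix all other variables. Each tuple uses the current variable for at most one index $i$, and requires it to lie in an upper half-line. A union of such conditions is at least as likely for independent copies as for a single variable. So the probability that some tuple succeeds does not decrease. This is the usual proof of the BK inequality.

We now have independent truncated fields. Restore their tails. Up to the stated error, some tuple has each $A_i$ open in $\varphi^i$ at level $h-2\delta_i$. Write $\varphi^i=\xi^i+\zeta^i$ as in \eqref{sprinkle}. Up to the same error, $|\zeta^i|\le(ds_i)^2$ on $\Omega$. Select a successful tuple using only the open sets at the lowered levels. By \eqref{sprinkle}, each $A_i$ is open at level $h$ with conditional probability at least $1/2$, independently for different $i$. \qed

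\begin{thebibliography}{99}
\bibitem{AN} M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} 36, 1984.
\bibitem{AO} S. Alexander and R. Orbach. Density of states on fractals: ``fractons''. \emph{J. Physique Lett.} 43, 1982.
\bibitem{BJKS} M. T. Barlow, A. A. J\'arai, T. Kumagai and G. Slade. Random walk on the incipient infinite cluster for oriented percolation in high dimensions. \emph{Comm. Math. Phys.} 278, 2008.
\bibitem{Be} W. Beckner. Inequalities in Fourier analysis. \emph{Ann. of Math.} 102, 1975.
\bibitem{BH} A. Blanc-Renaudie and T. Hutchcroft. Super-Brownian limits and the $k$-point function for high-dimensional percolation. arXiv:2607.22387.
\bibitem{CD} Z. Cai and J. Ding. One-arm exponent of critical level-set for metric graph Gaussian free field in high dimensions. arXiv:2307.04434.
\bibitem{CL} J. \v Cern\'y and R. Locher. Scaling limits for the critical level-set percolation of the Gaussian free field on regular trees. arXiv:2510.14786.
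\bibitem{DM} V. Dewan and S. Muirhead. Upper bounds on the one-arm exponent for dependent percolation models. \emph{Probab. Theory Related Fields} 185, 2023.
\bibitem{DR} A. Drewitz and P.-F. Rodriguez. High-dimensional asymptotics for percolation of Gaussian free field level sets. \emph{Electron. J. Probab.} 20, 2015. Numbering as in arXiv:1310.1041.
\bibitem{DGRS} H. Duminil-Copin, S. Goswami, P.-F. Rodriguez and F. Severo. Equality of critical parameters for percolation of Gaussian free field level-sets. \emph{Duke Math. J.} 172, 2023.
\bibitem{DP} H. Duminil-Copin and R. Panis. An alternative approach for the mean-field behaviour of spread-out Bernoulli percolation in dimensions $d>6$. Preprint, 2024.
\bibitem{DRT} H. Duminil-Copin, A. Raoufi and V. Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189, 2019.
\bibitem{EGPS} D. van Engelenburg, C. Garban, R. Panis and F. Severo. One-arm exponents of high-dimensional percolation revisited. Preprint, 2025.
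\bibitem{GJ} S. Ganguly and K. Jing. Critical level set percolation for the GFF in $d>6$: comparison principles and some consequences. arXiv:2412.17768.
\bibitem{GN} S. Ganguly and K. Nam. The ant on loops: Alexander--Orbach conjecture for the critical level set of the Gaussian free field. Preprint, 2024.
\bibitem{HS} T. Hara and G. Slade. Mean-field critical behaviour for percolation in high dimensions. \emph{Comm. Math. Phys.} 128, 1990.
\bibitem{H1} T. Hutchcroft. New critical exponent inequalities for percolation and the random cluster model. arXiv:1901.10363.
\bibitem{H2} T. Hutchcroft. On the derivation of mean-field percolation critical exponents from the triangle condition. arXiv:2106.06400.
\bibitem{Ke} H. Kesten. Subdiffusive behavior of random walk on a random cluster. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 22, 1986.
\bibitem{KN} G. Kozma and A. Nachmias. The Alexander--Orbach conjecture holds in high dimensions. \emph{Invent. Math.} 178, 2009.
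\bibitem{LS} J. L. Lebowitz and H. Saleur. Percolation in strongly correlated systems. \emph{Physica A} 138, 1986.
\bibitem{Lu} T. Lupu. From loop clusters and random interlacements to the free field. \emph{Ann. Probab.} 44, 2016.
\bibitem{NP} A. Nachmias and Y. Peres. Critical random graphs: diameter and mixing time. \emph{Ann. Probab.} 36, 2008.
\bibitem{OSSS} R. O'Donnell, M. Saks, O. Schramm and R. Servedio. Every decision tree has an influential variable. \emph{Proc. 46th FOCS}, 2005.
\bibitem{Pi} L. D. Pitt. Positively correlated normal variables are associated. \emph{Ann. Probab.} 10, 1982.
\bibitem{RSZ} P.-F. Rodriguez, J. Shi and W. Zhang. On the one-arm probability for the metric graph Gaussian free field in high dimensions. arXiv:2611.05357.
\bibitem{RS} P.-F. Rodriguez and A.-S. Sznitman. Phase transition and level-set percolation for the Gaussian free field. \emph{Comm. Math. Phys.} 320, 2013.
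\bibitem{Sa} A. Sapozhnikov. Upper bound on the expected size of the intrinsic ball. \emph{Electron. Commun. Probab.} 15, 2010.
\bibitem{W1} W. Werner. On clusters of Brownian loops in $d$ dimensions. In \emph{In and Out of Equilibrium 3}, Birkh\"auser, 2021.
\bibitem{W2} W. Werner. A switching identity for cable-graph loop soups and Gaussian free fields. arXiv:2502.06754.
\end{thebibliography}

\end{document}
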